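# Smooth fit and optimal reflection for convex singular control in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study singular control of a linear diffusion in $\mathbb R^n$ with a uniformly convex running cost and a general proportional cost of action. We prove that the optimal control never jumps after time zero, and that second-order smooth fit holds wherever no immediate jump is made. Both results allow degenerate noise and a shared resource constraint. Without the constraint, the optimal state is the unique solution of a Skorokhod problem. If in addition the noise is nondegenerate, we obtain classical solutions in the two standard models. For smooth data and smooth gradient constraints, the free boundary is smooth and the value function is $C^{2,1}$. This extends the two-dimensional theorem of Soner and Shreve (1989) to all dimensions. For $n$-firm irreversible investment, the value function is $C^{2,\alpha}$, corners included. For a general convex gradient constraint, $C^2$ regularity can fail.

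## 1. Introduction

Chiarolla, Ferrari and Riedel [CFR] study a planner who invests irreversibly in several firms out of a common stock of resources. They characterize the optimum by Kuhn–Tucker conditions. For one firm, such conditions lead to an explicit running supremum [Ba]. For several coupled firms, they do not reveal what the optimal policy looks like.

This is an instance of a basic open problem in multidimensional singular control. One expects that, after an initial jump, the optimal state is a continuous process reflected at the boundary of a no-action region. One also expects the value function to be $C^2$ across that boundary, which is the principle of smooth fit of [BSW]. We address both questions for convex problems with Brownian shocks.

### 1.1 Setting

A control is an adapted càdlàg process $\xi$ of finite variation, with $\xi_{0-}=0$ and values in a set $\Theta\subset\mathbb R^n$. The state and the value function are
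$$X_t=x+\int_0^t b(X_s)\,ds+\sqrt2\,\sigma W_t-\xi_t,\qquad u(x)=\inf_\xi\,\mathbb E\int_{[0,\infty)}e^{-t}\big[h(X_t)\,dt+\ell(d\xi_t)\big].$$
Here $W$ is an $m$-dimensional Brownian motion and $\ell(d\xi)=\ell(d\xi/d|\xi|)\,d|\xi|$. We assume throughout:

* $h\in C^2(\mathbb R^n)$, $h\ge0$, and $\lambda I\le D^2h\le\Lambda I$ with $\lambda>0$.
* $b(x)=b_0+Ax$, and the eigenvalues of $A$ have real part less than $1/2$. The constant $n\times m$ matrix $\sigma$ is arbitrary.
* $\ell(z)=\sup_{p\in K}p\cdot z\in[0,\infty]$, where $K$ is closed and convex with $0\in\operatorname{int}K$.
* $\Theta$ is closed and convex with $0\in\Theta$.

The unit ball gives $\ell(z)=|z|$. The Brownian, convex-cost version of the planner's problem is
$$K=\prod_i(-\infty,c_i],\qquad \Theta=\Big\{z:\sum_i z_i\le\theta_0\Big\}.$$
There $\xi^i$ is the investment in firm $i$, $c_i$ is its price, $X^i$ is excess demand, and $\theta_0$ is the stock of resources.

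There is a unique optimal control, and $u$ is convex and $C^{1,1}$ (Section 2). Let $\pi(x)=X_0$ be the optimal state just after the initial jump, and put
$$\Gamma=\{x:\pi(x)=x\},\qquad \mathcal C=\{x:\nabla u(x)\in\operatorname{int}K\},\qquad f=u-h-b\cdot\nabla u .$$
We write $N_K(p)$ for the outer normal cone of $K$ at $p$.

### 1.2 Previous results

The general theory of gradient constraints gives at most $C^{1,1}$ regularity [Ev, HM]. Apart from explicitly solvable cases, the best previous results that I know are the following.

* **Euclidean cost.** For $n=2$, Soner and Shreve [SS1] proved $C^2$ regularity of the value function and of the free boundary, and constructed the reflected process. For general $n$, Kruk [Kr] bypassed regularity. He characterized the optimum through a *modified* Skorokhod problem, which allows jumps along the boundary.
* **One direction of control.** Regularity holds in all dimensions [SS2]. Dianetti and Ferrari [DF] obtained the modified Skorokhod characterization with drift, under sign conditions. They note that the general characterization problem is open even for linear-quadratic models.
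* **Several directions of control.** Williams, Chow and Menaldi [WCM] proved free boundary regularity away from *corners*, the points where several constraints bind. See [CH] for the planar problem. In 2026 Chen and Qian [CQ] treated a transaction cost model. They proved $C^{2,\alpha}$ regularity away from corners for all $n$, and at corners for $n=2$. Their argument does not cover corners for $n\ge3$.

### 1.3 New results

**Theorem A.** *Under the standing assumptions:*

1. *At every $y\in\Gamma$, the matrix $\sigma^{T}D^2u(z)\sigma$ has an essential limit $M(y)$ as $z\to y$, and $\operatorname{tr}M(y)=f(y)$.*
2. *The optimal control almost surely has no jump in $(0,\infty)$.*

**Theorem B.** *Let $\Theta=\mathbb R^n$.*

1. *We have $\mathcal C\subset\Gamma\subset\overline{\mathcal C}$, and $\nabla u:\Gamma\to K$ is a bijection. If $p=\nabla u(x)$, then $\{\nabla u=p\}=\pi(x)+N_K(p)$, and $\pi(x)$ is the unique maximizer of $f$ on this set.*
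2. *For $x\in\Gamma$ there is exactly one continuous control with $\xi_0=0$ such that*
$$X_t\in\Gamma\ \text{ for all }t,\qquad \frac{d\xi}{d|\xi|}(t)\in N_K(\nabla u(X_t))\quad d|\xi|\text{-a.e.}\tag{1.1}$$
*It is the optimal control.*
3. *If $\sigma$ is invertible, then $D^2u$ has an essential limit at $x\in\overline{\mathcal C}$ if and only if $x\in\Gamma$.*

**Theorem C.** *Let $\Theta=\mathbb R^n$ and let $\sigma$ be invertible. Assume one of the following:*

* *(a) $A=0$, and $\ell(z)=\sum_i\ell_i(z^i)$ in some linear coordinates $z^i$.*
* *(b) $h\in C^3$, and $\partial K$ is a $C^3$ hypersurface.*

*Then $u\in C^{2,\alpha}_{\rm loc}(\mathbb R^n)$ for some $\alpha>0$, and $\Gamma=\overline{\mathcal C}$. Thus (1.1) is the classical Skorokhod problem in $\overline{\mathcal C}$.*

*In case (b), $\partial\mathcal C$ is locally a $C^{1,\alpha}$ hypersurface, and the direction of reflection is transversal to it. If $h$ and $\partial K$ are $C^\infty$, then $\partial\mathcal C$ is $C^\infty$ and $u\in C^\infty(\overline{\mathcal C})\cap C^{2,1}_{\rm loc}(\mathbb R^n)$. Moreover $u$ is not $C^3$ near any point of $\partial\mathcal C$.*

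Case (a) covers irreversible and partially reversible investment in any number of firms, with correlated shocks and coupled costs. Some hypothesis on $K$ is necessary.

**Proposition D.** *Let $n=2$, $\sigma=I$, $b=0$, $\Theta=\mathbb R^2$ and $h(x)=|x|^2$. If $K$ is compact and its corners are dense in $\partial K$, then $\Gamma\ne\overline{\mathcal C}$ and $u\notin C^2$.*

Under a resource constraint we claim only Theorem A. We do not treat state-dependent volatility or the general filtrations of [CFR]. For general polyhedra, Theorems A and B apply, but we leave open whether $\Gamma$ is closed.

**Method.** We perturb the *noise*. Revealing some noise early can only help the controller, and this bounds the Hessian above by a continuous matrix field. Changing the clock identifies the trace of that field. As in the Evans–Krylov theorem, a one-sided matrix bound with nearly equal traces is a two-sided bound. The second variation of the same change of clock excludes jumps.

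## 2. Preliminaries

The facts in this section are standard. Filtrations satisfy the usual conditions. Constants never depend on $\Theta$.

Let $\mathcal H$ be the Hilbert space of progressive processes with inner product $\langle Z,Z'\rangle=\mathbb E\int_0^\infty e^{-t}Z_t\cdot Z'_t\,dt$. The operator
$$(SZ)_t=Z_t+\int_0^tAe^{A(t-s)}Z_s\,ds$$
is bounded on $\mathcal H$ and has a bounded inverse. The state equation reads $X=S(Z-\xi)$, with input $Z=Z[x,W]:=x+b_0t+\sqrt2\sigma W_t$.

Let $U(Z)$ be the value of the problem with an arbitrary input $Z\in\mathcal H$. Put $\mathcal I(\xi)=\mathbb E\int e^{-t}\ell(d\xi_t)$ for controls, and $\mathcal I=\infty$ elsewhere on $\mathcal H$. This functional is convex. It is lower semicontinuous by the bound $\ell\ge c|\cdot|$, pathwise lower semicontinuity and Fatou's lemma. The running cost is strongly convex, so there is a unique minimizer $\xi$. Its state $X$ satisfies
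$$\mathcal I(\xi')-\mathcal I(\xi)\ge\langle\nabla h(X),S(\xi'-\xi)\rangle\quad\text{for all }\xi'.\tag{2.1}$$
It follows that any control with the same input and with state $\tilde X$ costs at least
$$U(Z)+\tfrac\lambda2\|\tilde X-X\|^2.\tag{2.2}$$
If $X'$ is the optimal state for another input $Z'$, then
$$0\le U(Z')-U(Z)-\langle\nabla h(X),S(Z'-Z)\rangle\le C\|Z'-Z\|^2,\tag{2.3}$$
$$\lambda\|X-X'\|^2\le\langle\nabla h(X)-\nabla h(X'),S(Z-Z')\rangle,\qquad\|X-X'\|\le C\|Z-Z'\|.\tag{2.4}$$
The lower bound in (2.3) follows from (2.1) and convexity of $h$. The upper bound follows by using $\xi$ for $Z'$. Adding the two versions of (2.1) gives (2.4). In particular $u$ is convex and $0\le D^2u\le CI$.

Suppose $W$ is a Brownian motion for a larger filtration. By Jensen's inequality, conditioning a control on $W$ does not increase its cost. So $u(x)$, and the optimal control as a functional of $W$, do not depend on the filtration. The same holds conditionally on a random initial point known at time zero.

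We use the **Markov property**: for a bounded stopping time $\tau$, conditionally on $\mathcal F_\tau$, the process $X_{\tau+\cdot}$ is the optimal state for the initial point $X_\tau$ and the constraint $\Theta-\xi_\tau$. Otherwise, replacing the tail of $\xi$ by the optimal tail would lower the cost. Comparison with the strategy that waits for a short time and then acts optimally gives
$$\operatorname{tr}(\sigma^TD^2u\,\sigma)\ge f\quad\text{a.e.}\tag{2.5}$$

Finally, define the adjoint process
$$Y_t=\mathbb E\Big[\int_t^\infty e^{(A^T-I)(s-t)}\nabla h(X_s)\,ds\,\Big|\,\mathcal F_t\Big].$$
Brownian martingales are continuous, so $Y$ is continuous, and $\sup_{s\le t}|Y_s|\in L^2$ for each $t$. By (2.3), $Y_0=\nabla u(x)$. If $\eta$ is adapted, is constant after a bounded time and has square-integrable total variation, then Fubini's theorem gives
$$\langle\nabla h(X),S\eta\rangle=\mathbb E\int e^{-t}\,Y_t\cdot d\eta_t.\tag{2.6}$$

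## 3. Smooth fit

Let $0<T\le1$, and let $X$ be the optimal state from $x$. Define a symmetric $m\times m$ matrix $H_T(x)$ by
$$e^TH_T(x)e=\frac1{\sqrt2\,T}\big\langle\nabla h(X),\,S(\sigma ee^TW_{\cdot\wedge T})\big\rangle .$$
By (2.4),
$$|H_T(x)-H_T(x')|\le CT^{-1/2}|x-x'|.\tag{3.1}$$

**Lemma 3.1 (early information).** *We have $\sigma^TD^2u\,\sigma\le H_T+C\sqrt T\,I$ almost everywhere.*

*Proof.* Let $u$ be twice differentiable at $x$. Fix a unit vector $e\in\mathbb R^m$, a small $\kappa>0$ and an independent scalar Brownian motion $\beta$. Put $\varepsilon=2\kappa-\kappa^2$. Then
$$\tilde W=W-\kappa ee^TW_{\cdot\wedge T}+\sqrt\varepsilon\,e\,\beta_{\cdot\wedge T}$$
is a Brownian motion. Let $(\tilde X,\tilde\xi)$ be optimal for $Z[x,\tilde W]$. By (2.4), $\|\tilde X-X\|\le C\sqrt{\varepsilon T}$.

Now enlarge the filtration so that all of $\beta$ is known at time zero. Put
$$\delta_t=\sqrt{2\varepsilon}\,(\beta_T-\beta_{t\wedge T})\,\sigma e,\qquad\zeta=x+\sqrt{2\varepsilon}\,\beta_T\,\sigma e,$$
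and consider the input
$$Z'=Z[x,\tilde W]+\delta=Z[\zeta,W]-\sqrt2\,\kappa\,\sigma ee^TW_{\cdot\wedge T}.$$
We have $\|\delta\|\le C\sqrt\varepsilon\,T$. Also $\langle\nabla h(X),S\delta\rangle=0$, since $\delta$ is centered and independent of $W$. The control $\tilde\xi$ is still admissible, so
$$U(Z')\le u(x)+\langle\nabla h(\tilde X)-\nabla h(X),S\delta\rangle+C\|\delta\|^2\le u(x)+C\varepsilon T^{3/2}.$$
On the other hand, $W$ is still a Brownian motion and $\zeta$ is known at time zero. So (2.3), applied at $Z[\zeta,W]$, gives
$$U(Z')\ge\mathbb E\,u(\zeta)-2\kappa T\,\mathbb E\,e^TH_T(\zeta)e .$$
Finally, $\mathbb E\,u(\zeta)=u(x)+\varepsilon T\,e^T\sigma^TD^2u(x)\sigma e+o(\varepsilon)$. Combine these, divide by $\varepsilon T$ and let $\kappa\to0$. ∎

For small $|\varepsilon|$, put $\vartheta(t)=t+\varepsilon(t\wedge T)$ and $\kappa=\sqrt{1+\varepsilon}-1$. The formula $W^\varepsilon_{\vartheta(t)}=W_t+\kappa W_{t\wedge T}$ defines a Brownian motion for the time-changed filtration.

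**Lemma 3.2 (change of clock).** *For every $x$,*
$$T\operatorname{tr}H_T(x)=\mathbb E\int e^{-t}(t\wedge T)\big[h(X_t)dt+\ell(d\xi_t)\big]-\mathbb E\int_0^Te^{-t}\big[h(X_t)+Y_t\cdot b(X_t)\big]dt.\tag{3.2}$$
*If $X'$ is optimal for $Z[x,W^\varepsilon]$, $|x|\le R$ and $|\varepsilon|\le1/2$, then*
$$\frac1T\int_0^T\mathbb E|X'_{(1+\varepsilon)t}-X_t|^2dt\le C_R\,\varepsilon^2.\tag{3.3}$$

*Proof.* Comparison with the zero control gives $u(x)+\|X\|^2\le C_R$. For the noise $W^\varepsilon$, use the control $\xi\circ\vartheta^{-1}$. Let $\hat X_t$ be its state at time $\vartheta(t)$. Then
$$\hat X-X=S\Big(\varepsilon\int_0^{\cdot\wedge T}b(\hat X_s)\,ds+\sqrt2\,\kappa\sigma W_{\cdot\wedge T}\Big).$$
By Gronwall's lemma,
$$\sup_{t\le T}\mathbb E|\hat X_t-X_t|^2+\|\hat X-X\|^2\le C_R\varepsilon^2T.\tag{3.4}$$
So replacing $b(\hat X)$ by $b(X)$ above changes the right side by $O(\varepsilon^2T)$ in $\mathcal H$.

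The cost of this control is
$$J(\varepsilon)=\mathbb E\int e^{-\vartheta(t)}\big[\vartheta'(t)h(\hat X_t)\,dt+\ell(d\xi_t)\big].$$
We have $\vartheta'=1+\varepsilon1_{t<T}$ and $e^{-\vartheta(t)}=e^{-t}(1-\varepsilon(t\wedge T)+O(\varepsilon^2T^2))$. Expand $h(\hat X)$ around $X$, and use (3.4) and (2.6). Writing $F$ for the right side of (3.2), we obtain
$$J(\varepsilon)-u(x)=2\kappa T\operatorname{tr}H_T(x)-\varepsilon F+O(\varepsilon^2T).$$
The left side is nonnegative for both signs of $\varepsilon$, and $2\kappa=\varepsilon-\kappa^2$. This proves (3.2).

By Lemma 3.1 and (3.1), $\operatorname{tr}H_T\ge-C$ everywhere. Hence $J(\varepsilon)-u(x)\le C_R\varepsilon^2T$. Now (2.2) and (3.4) give (3.3). ∎

**Proof of Theorem A.1.** Let $y\in\Gamma$, and divide (3.2) at $y$ by $T$. Since $\xi_0=0$, the first term tends to $u(y)$ as $T\to0$. The integrand in the second term is right-continuous and bounded below by $-C(1+\sup_{s\le1}|Y_s|^2)$. Fatou's lemma gives
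$$\limsup_{T\to0}\operatorname{tr}H_T(y)\le f(y).$$
For almost every $z$, the matrix $H_T(z)+C\sqrt T I-\sigma^TD^2u(z)\sigma$ is positive semidefinite. Its norm is therefore at most its trace. By (2.5), that trace is at most $\operatorname{tr}H_T(z)-f(z)+C\sqrt T$. As $H_T$ and $f$ are continuous,
$$\lim_{T\to0}\ \operatorname*{ess\,lim\,sup}_{z\to y}\big|\sigma^TD^2u(z)\sigma-H_T(y)\big|=0.$$
Thus the essential limit exists, and
$$M(y)=\lim_{T\to0}H_T(y).\tag{3.5}$$
Its trace is at most $f(y)$, and at least $f(y)$ by (2.5). ∎

## 4. There are no jumps

Fix $R,d>0$. For the optimal state from $x$ and for $t_0\le1$, put
$$\tau=\inf\{t:|X_t-x|>d\},\qquad\mathcal E=\{0<\tau\le t_0/2,\ \ |X_t-x|\ge2d\text{ for all }t\in[\tau,t_0]\}.$$

**Lemma 4.1.** *There is $\eta>0$ such that $\mathbb P(\mathcal E)\le1-\eta$ for all $|x|\le R$, all $t_0\le1$ and all $\Theta$.*

*Proof.* Suppose $\mathbb P(\mathcal E)>1-\eta$ with $\eta$ small. Let $F(t)=\mathbb P(\tau\le t)$ and $T=\inf\{t:F(t)\ge1/2\}$. Then $0<T\le t_0/2$. For any two copies $X,X'$ of the optimal state, with exit times $\tau,\tau'$, and for $s,t\le t_0$,
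$$\mathbb P(1_{\tau\le s}\ne1_{\tau'\le t})\le d^{-2}\,\mathbb E|X_s-X'_t|^2+2\eta.\tag{4.1}$$

We first show that $\tau/T$ is nearly deterministic, using the Gaussian rotation trick (see [KO]). Let $\bar W$ be an independent copy of $W$. For $0\le j\le N$, let $W^j$ equal $\cos(\frac{\pi j}{2N})W+\sin(\frac{\pi j}{2N})\bar W$ on $[0,2T]$, and let it have the increments of $W$ afterwards. By (2.4), the optimal states satisfy $\|X^{j+1}-X^j\|^2\le CT/N^2$.

The processes $X^0$ and $X^N$ are independent on $[0,2T]$. Summing (4.1) over consecutive $j$ therefore gives
$$\frac1T\int_0^{2T}2F(1-F)\,dt\le\frac CN+4N\eta .$$
Since $|F(t)-1_{t\ge T}|\le2F(t)(1-F(t))$, the choice $N\approx\eta^{-1/2}$ yields
$$\frac1T\int_0^{2T}|F(t)-1_{t\ge T}|\,dt\le C\sqrt\eta .$$
Combine this with (4.1) and (3.3). For $0<\varepsilon\le1/2$,
$$\frac\varepsilon{1+\varepsilon}-C\sqrt\eta\le\frac1T\int_0^T\big[F((1+\varepsilon)t)-F(t)\big]dt\le C\varepsilon^2+2\eta .$$
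This is false if first $\varepsilon$ and then $\eta$ are chosen small. ∎

**Proof of Theorem A.2.** Let $\tau_*>0$ be the first positive time at which $X$ jumps by more than $4d$. In the Brownian filtration it is predictable. Choose bounded stopping times $\tau_k\uparrow\tau_*$ with $\tau_k<\tau_*$. Put
$$G=\{\tau_*<\infty,\ |X_{\tau_*-}|<R\},\qquad G_{t_0}=G\cap\{|X_t-X_{\tau_*-}|\ge3d\text{ on }[\tau_*,\tau_*+t_0]\}.$$
On $G_{t_0}$, for all large $k$, we have $|X_{\tau_k}|\le R$ and the event $\mathcal E$ occurs for $X_{\tau_k+\cdot}$. The Markov property, Lemma 4.1 and Fatou's lemma give
$$\mathbb P(G_{t_0}\cap G')\le(1-\eta)\,\mathbb P(G')\qquad\text{for }G'\in\textstyle\bigcup_k\mathcal F_{\tau_k}.$$
By the monotone class theorem this extends to the generated $\sigma$-field, which contains $G$. Take $G'=G$ and let $t_0\downarrow0$. By right-continuity $G_{t_0}\uparrow G$, so $\mathbb P(G)\le(1-\eta)\mathbb P(G)$. Hence $\mathbb P(G)=0$ for all $R$ and $d$. ∎

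## 5. Reflection: proofs of Theorem B and Proposition D

From now on $\Theta=\mathbb R^n$. An initial jump shows that $u(x+z)\le u(x)+\ell(z)$, so $\nabla u\in K$. The Markov property gives $Y_t=\nabla u(X_t)$, and $X_\tau\in\Gamma$ a.s. for every bounded stopping time $\tau$. It also shows that $x$ and $\pi(x)\in\Gamma$ have the same optimal state. Hence
$$\nabla u\circ\pi=\nabla u,\qquad H_T\circ\pi=H_T,\qquad H_T\to M\circ\pi\ \text{ pointwise}.\tag{5.1}$$

Apply (2.1) and (2.6) with $\xi'=\xi-\xi_{\cdot\wedge\tau}$, where $\tau$ and $|\xi|_\tau$ are bounded. This gives $\mathbb E\int_{[0,\tau]}e^{-t}[\ell(d\xi)-Y\cdot d\xi]\le0$. Since $Y\in K$, we conclude that $\ell(d\xi)=Y\cdot d\xi$. In other words,
$$d\xi/d|\xi|\in N_K(\nabla u(X_t))\quad d|\xi|\text{-a.e., including }t=0.\tag{5.2}$$

**Part 1.** Let $p=\nabla u(x)$ and $y=\pi(x)$. By (2.4), points with the same gradient have the same optimal state. So (5.2) gives $\{\nabla u=p\}\subset y+N_K(p)$. Conversely, if $z\in N_K(p)$, then
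$$u(y+z)\le u(y)+\ell(z)=u(y)+p\cdot z,$$
and convexity forces $\nabla u(y+z)=p$. It follows that $\nabla u$ is injective on $\Gamma$ and that $\mathcal C\subset\Gamma$.

By Lemma 3.1, (2.5) and continuity, $f\le\operatorname{tr}H_T+C\sqrt T$ everywhere. So $f\le f\circ\pi$ by (5.1). On $\{\nabla u=p\}$, the function $f$ is an affine function minus $h$, so it is strictly concave. Therefore $y$ is its unique maximizer. In particular
$$\Gamma=\{x:\lim_{T\to0}\operatorname{tr}H_T(x)\le f(x)\},\tag{5.3}$$
and $\Gamma$ is a Borel set.

Since $f(y)=\operatorname{tr}M(y)\ge0$, we have $h(y)\le u(0)+p\cdot(y-b(y))$. Thus
$$|\pi(x)|\le C(1+|\nabla u(x)|).\tag{5.4}$$
Consequently the range of $\nabla u$ is closed. It contains $0$, because $u$ is bounded below. By invariance of domain, $\nabla u(\mathcal C)$ is open. As $\operatorname{int}K$ is connected, the range is all of $K$.

It remains to show that $y\in\overline{\mathcal C}$. For $0<t<1$ choose $y_t\in\mathcal C$ with $\nabla u(y_t)=tp$. Monotonicity of $\nabla u$ gives $p\cdot(y_t-y)\le0$. By (5.4), $y_t$ is bounded. Any cluster point as $t\uparrow1$ has the form $y+z$ with $z\in N_K(p)$. Then $\ell(z)=p\cdot z\le0$, so $z=0$.

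**Part 2.** The optimal control satisfies (1.1), by Theorem A.2, (5.2) and the optional section theorem.

Conversely, let $(X,\xi)$ be a continuous solution of (1.1). Let $u_\delta$ be mollifications of $u$. By Theorem A.1, $\operatorname{tr}(\sigma^TD^2u_\delta\sigma)\to f$ boundedly at *every* point of $\Gamma$. We may therefore pass to the limit in Itô's formula. It shows that
$$e^{-t}u(X_t)+\int_0^te^{-s}\big[h(X_s)ds+\ell(d\xi_s)\big]$$
is a nonnegative local martingale. So $\xi$ costs at most $u(x)$, and it is the unique optimal control.

**Part 3.** When $\sigma$ is invertible, a linear change of variables makes $\sigma=I$. We assume this in the rest of the paper.

One implication is Theorem A.1. Suppose that $D^2u$ has an essential limit at $x\in\overline{\mathcal C}$. Its trace is $f(x)$, since $\Delta u=f$ in $\mathcal C$. The function
$$\Delta_r(z)=2nr^{-2}\big(\operatorname{avg}_{\partial B_r(z)}u-u(z)\big)$$
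is a weighted average of $\Delta u$ over $B_r(z)$. It is convex on the segment $[\pi(x),x]$, because $u$ is convex everywhere and affine on that segment. As $r\to0$, it tends to $f$ at both endpoints. By (2.5), its lower limit at the midpoint is at least $f$. Strict concavity of $f$ on the segment forces $x=\pi(x)$. ∎

For $y\in\Gamma$, Theorem A.1 says that $\nabla u$ is strictly differentiable at $y$, with derivative $M(y)$. By Part 1,
$$M(y)z=0\quad\text{for }z\in N_K(\nabla u(y)).\tag{5.5}$$

**Proof of Proposition D.** Suppose $\Gamma=\overline{\mathcal C}$. By (5.4) this set is compact, so $\nabla u:\Gamma\to K$ is a homeomorphism. By (5.5), $M$ vanishes at the preimages of corners. Since $M$ is continuous on $\Gamma$, it vanishes on $\partial\mathcal C$.

In $\mathcal C$ we have $M-\Delta M=2I$. The maximum principle gives $u_{12}=0$ and $u_{11}=u_{22}$ there. Differentiating these identities shows that $M$ is locally constant. Hence $M=2I$ in $\mathcal C$, which contradicts its boundary values. So $\Gamma\neq\overline{\mathcal C}$, and $u\notin C^2$ by Theorem B.3. ∎

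## 6. Separable costs: proof of Theorem C(a)

Here $S$ is the identity. Write $|z|_\infty=\max_i|z^i|$, and let $\|\cdot\|_q$ be the norm of $L^q(e^{-t}dt\otimes\mathbb P)$. We first improve (2.4), in the spirit of Meyers' estimate [Me].

**Lemma 6.1.** *There is $q>2$ such that optimal controls satisfy $\|\xi-\xi'\|_q\le C\|Z-Z'\|_q$.*

*Proof.* Let $\eta=\xi-\xi'$. Define $\Psi$ by $\Psi(z)^i=z^i\min(|z^i|,R)^\varepsilon$. Each coordinate function is increasing and Lipschitz.

For small $\delta>0$, consider the controls $\xi-\delta\Psi(\eta)$ and $\xi'+\delta\Psi(\eta)$. By the chain rule, their $i$-th differentials are
$$(1-\theta_i)\,d\xi^i+\theta_i\,d\xi'^i\qquad\text{and}\qquad\theta_i\,d\xi^i+(1-\theta_i)\,d\xi'^i,$$
with processes $\theta_i\in[0,1]$. Since $\ell$ is separable and sublinear, their total action cost is at most $\mathcal I(\xi)+\mathcal I(\xi')$. So (2.1) gives
$$\langle\nabla h(X)-\nabla h(X'),\Psi(\eta)\rangle\ge0 .$$
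Here $\nabla h(X)-\nabla h(X')=G(Z-Z'-\eta)$ for a matrix process with $\lambda I\le G\le\Lambda I$.

Put $\rho=\min(|\eta|_\infty,R)^\varepsilon$. Since $t(1-t^\varepsilon)\le\varepsilon$ on $[0,1]$, we have $|\Psi(\eta)-\rho\eta|\le C\varepsilon\rho|\eta|$. Fix $\varepsilon$ so small that $G\eta\cdot\Psi(\eta)\ge\frac\lambda2\rho|\eta|^2$, and let $q=2+\varepsilon$. Note that $\rho^{q/\varepsilon}\le C\rho|\eta|^2$. The Cauchy–Schwarz and Hölder inequalities give
$$\int\rho|\eta|^2\le C\int\rho|Z-Z'|^2\le C\Big(\int\rho|\eta|^2\Big)^{\varepsilon/q}\|Z-Z'\|_q^2 .$$
The left side is finite. Rearrange and let $R\to\infty$. ∎

Put $v(t)=\mathbb E|\xi_t-\mathbb E\xi_t|^2$. Apply the lemma with $W$ resampled independently on $[0,T]$, keeping its later increments. For $t\le T$, the variables $\xi_t$ and $\xi'_t$ are independent and identically distributed. Thus $\int_0^Tv^{q/2}dt\le CT^{q/2}$. Hölder's inequality on dyadic intervals gives
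$$\int_0^Tv(t)^{1/4}\,\frac{dt}t\le CT^\beta,\qquad\beta=\frac{q-2}{4q}.\tag{6.1}$$

**Lemma 6.2.** *We have $\operatorname{tr}H_T(x)\le f(x)+CT^\beta$, uniformly for $x$ in bounded subsets of $\Gamma$.*

*Proof.* Let $p=\nabla u(x)$, and let $P$ be the tangent affine function of $u$ at $x$. Put
$$\bar u=u-P\ge0,\qquad\bar\ell(z)=\ell(z)-p\cdot z\ge0,\qquad\bar h=h-P+p\cdot b_0\ge-C .$$
By dynamic programming and Itô's formula for $e^{-t}P(X_t)$, every control of integrable variation on $[0,T]$ satisfies
$$\mathbb E\Big[\int_{[0,T]}e^{-t}\big(\bar h(X_t)dt+\bar\ell(d\xi_t)\big)+e^{-T}\bar u(X_T)\Big]\ge0.\tag{6.2}$$
Equality holds for the optimal control. For that control, therefore,
$$\mathbb E\Big[\int_{[0,T]}\bar\ell(d\xi)+\bar u(X_T)\Big]\le CT.\tag{6.3}$$
Also $\mathbb E|X_t|^2\le C(1+\mathbb E|Y_t|^2)\le C$ for $t\le1$, by (5.4). In particular $v$ and $\varphi(t):=\mathbb E\,\bar h(X_t)$ are bounded on $[0,1]$.

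We compare with a strategy that makes the nearly certain part of $\xi_T$ at once. Let $\mu=\mathbb E\xi_T$ and $\delta>0$. Define
$$z^i=\operatorname{sign}(\mu^i)(|\mu^i|-\delta)^+,\qquad G=\{|\xi_T-\mu|_\infty\le\delta\}.$$
The competitor jumps by $z$ at time zero and then waits. At time $T$ it jumps by $\xi_T-z$ on $G$, and does nothing on $G^c$.

On $G$, each $z^i$ lies between $0$ and $\xi^i_T$. So the competitor reaches $X_T$, and
$$\bar\ell(z)+\bar\ell(\xi_T-z)=\bar\ell(\xi_T)\le\int_{[0,T]}\bar\ell(d\xi).$$
By (6.3), the expected loss from discounting is at most $CT^2$.

For $G^c$, use $\bar\ell(z)+\bar\ell(\mu-z)=\bar\ell(\mu)$, Jensen's inequality and (6.3):
$$\bar\ell(z)+\bar u(x+b_0T-z)\le\bar\ell(\mu)+\bar u(x+b_0T-\mu)\le CT .$$
Since $\bar u\ge0$ has bounded Hessian, $\bar u(y+e)\le2\bar u(y)+C|e|^2$. So the competitor's expected action and terminal costs on $G^c$ are at most
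$$C\,\mathbb E[T+|W_T|^2;G^c]\le CT\sqrt{v(T)}/\delta .$$

Its expected running cost at each time $t<T$ is at most $\bar h(\mathbb EX_T)+C(T+\delta)$, for bounded $\delta$. By convexity $\bar h(\mathbb EX_T)\le\varphi(T)$. Insert these bounds in (6.2). Take $\delta=v(T)^{1/4}$, or let $\delta\to0$ if $v(T)=0$. The mean $\bar\varphi(T)=\frac1T\int_0^T\varphi$ then satisfies
$$\bar\varphi(T)\le\varphi(T)+C\big(T+v(T)^{1/4}\big).$$
Now $\bar\varphi'=(\varphi-\bar\varphi)/T$. By Fatou's lemma, $\liminf_{T\to0}\bar\varphi(T)\ge\bar h(x)=-f(x)$. Integrating and using (6.1), we get $\bar\varphi(T)\ge-f(x)-CT^\beta$.

Finally, the Markov property turns (3.2) into $\operatorname{tr}H_T(x)=\frac1T\int_0^Te^{-t}\,\mathbb Ef(X_t)\,dt$. Here $f=\bar u-\bar h-b_0\cdot\nabla\bar u$ and $|\nabla\bar u|^2\le C\bar u$. So (6.3) gives $\mathbb Ef(X_t)\le-\varphi(t)+C\sqrt t$, and the lemma follows. ∎

By continuity, the inequality of Lemma 6.2 extends to $\overline\Gamma$. By (5.3), $\Gamma$ is closed, so $\Gamma=\overline{\mathcal C}$. The map $\pi$ is locally bounded and now has a closed graph. It is therefore continuous.

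On $\Gamma$, the matrix $H_T+C\sqrt TI-M$ is positive semidefinite with trace at most $CT^\beta$, locally uniformly. With (3.1) and (5.1), this gives
$$|M(\pi(x))-M(\pi(x'))|\le CT^\beta+CT^{-1/2}|x-x'| .$$
Taking $T=|x-x'|$ shows that $M\circ\pi$ is locally Hölder continuous.

It remains to identify $M\circ\pi$ with $D^2u$. Fix $x$, put $y=\pi(x)$, and let $0<t<1$. For $z$ near $x$, each coordinate of $z-\pi(z)-t(x-y)$ has the same sign as that coordinate of $z-\pi(z)$. The normal cones of $K$ are products of half-lines and copies of $\{0\}$. So Theorem B.1 gives
$$\nabla u(z)=\nabla u(z-t(x-y))\quad\text{for }z\text{ near }x.$$
Let $t\uparrow1$ and apply Theorem A.1 at $y$. We find that $D^2u$ has the essential limit $M(y)$ at $x$. Hence $u\in C^{2,\beta}_{\rm loc}$. ∎

## 7. Smooth constraints: proof of Theorem C(b)

Besides interior elliptic estimates, we use four published results.

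* **(R1)** If $\Delta u=P_1+O(|x|^{3/2})$ with $P_1$ affine, then $u=P+O(|x|^{7/2})$ for a cubic polynomial $P$ with $\Delta P=P_1$. Moreover $\operatorname{avg}_{B_r}|D^2(u-P)|\le Cr^{3/2}$ [CZ].
* **(R2)** A nonnegative solution of $\Delta v=c1_{v>0}$ on $\mathbb R^n$, with $c>0$ and bounded Hessian, is convex [C2].
* **(R3)** Let $w\ge0$ solve $\Delta w=a1_{w>0}$, with $a>0$ of class $C^{k-1,\alpha}$ and $k\ge1$. If the free boundary is a Lipschitz graph, then it is $C^{k,\alpha'}$ for some $\alpha'>0$ [C1, Bl, KN].
* **(R4)** Let $\Delta V=g$ in a $C^{k,\alpha}$ domain, $k\ge1$, with $V$ of class $C^1$ up to the boundary and $\nu\cdot\nabla V=0$ there. If $\nu\in C^{k,\alpha}$ is transversal and $g\in C^{k-1,\alpha}$, then $V$ is $C^{k+1,\alpha}$ up to the boundary [LZ].

The reduction to an obstacle problem follows the idea of [SS1]. Let $\gamma$ be the gauge of $K$, which is $C^3$ where it is positive. Put
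$$w=1-\gamma(\nabla u),\qquad\nu=\nabla\gamma(\nabla u),\qquad Q=D^2\gamma(\nabla u)\ge0 .$$
Then $w\ge0$ and $\mathcal C=\{w>0\}$. We work in the open set $\{w<1\}$, where $\nu\neq0$ and $Q$ are locally Lipschitz. All constants are local.

In $\mathcal C$, the function $u$ is $C^4$ and $M=D^2u$. With $L=\Delta+b\cdot\nabla$, we have $LM=M-D^2h-A^TM-MA$, which is bounded. So for every ball $B_d(x)\subset\mathcal C$ with $d\le1$,
$$|DM|\le C\big(d^{-1}\operatorname{osc}_{B_d(x)}M+d\big)\quad\text{on }B_{d/2}(x).\tag{7.1}$$

### Step 1. The Hessian outside $\mathcal C$

By Theorem B.1, each $x\notin\mathcal C$ has the form $y+s\nu(y)$, where $y=\pi(x)$ and $s=s(x)\ge0$. The gradient $\nabla u$ is constant on this ray. Extend $M$ from $\Gamma$ to $\mathbb R^n$ by
$$M(x)=(I+sM(y)Q(y))^{-1}M(y).\tag{7.2}$$
Along the ray, $0\le M\le M(y)$, $M\nu=0$ and $\partial_sM=-MQM$.

*We claim that $D^2u=M$ almost everywhere.* On $E_t=\{z\notin\mathcal C:s(z)>t\}$ we have $\nabla u(z)=\nabla u(z-t\nu(z))$. Almost every $x$ with $s(x)>0$ is a point of differentiability of $\nabla u$, and a density point of $E_t$ for every rational $t\in(0,s(x))$. Take difference quotients at such an $x$ within $E_t$, and then let $t\uparrow s(x)$. Since $\nabla u$ is strictly differentiable at $y$, we obtain
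$$D^2u(x)=M(y)\big(I-sQD^2u(x)\big).$$
This is (7.2).

*The extended $M$ is continuous at every $y\in\Gamma$.* Let $z\to y$, and let $y'$ be a cluster point of $\pi(z)$. Both $y'-y$ and $y-y'$ lie in $N_K(\nabla u(y))$, which contains no line. So $\pi(z)\to y$. Continuity now follows from (7.2) and the continuity of $M|_\Gamma$.

### Step 2. The obstacle problem

Define
$$a=\nu\cdot\big(\nabla h-\nabla u+A^T\nabla u+Mb\big)-\operatorname{tr}(MQM).$$
This is a $C^1$ function of $(x,\nabla u,M)$. Direct differentiation in $\mathcal C$ gives
$$\nabla w=-M\nu,\qquad D^2w=-\partial_\nu M-MQM,\qquad\Delta w=a.\tag{7.3}$$

Let $z\in\mathcal C$ tend to $x\in\partial\mathcal C$. By Lemma 3.1, (5.1) and (5.5),
$$\limsup\,(\nu^TM\nu)(z)\le\nu(x)^TM(\pi(x))\nu(x)=0.$$
Since $|M\nu|^2\le C\nu^TM\nu$, it follows that $w\in C^1$, with $\nabla w=0$ outside $\mathcal C$.

Next we show that $|\Delta w|\le C$ in the viscosity sense, by a translation argument of Radó type (compare [JL]). Only test functions touching from below at a point $x\notin\mathcal C$ need attention. Let $P$ be a quadratic polynomial that touches strictly, has invertible Hessian, and satisfies $\Delta P>\sup|a|$ near $x$. For small $e$, the function $w-P(\cdot-e)$ has a local minimum $x_e$ near $x$. By (7.3), $x_e\notin\mathcal C$. So $\nabla P(x_e-e)=0$, that is, $x_e=x+e$. Thus $w=0$ near $x$, which contradicts $\Delta P>0$.

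Hence $w\in W^{2,p}_{\rm loc}$ for all finite $p$, and
$$\Delta w=a1_{\mathcal C}\quad\text{a.e.}\tag{7.4}$$

We have $a(y)\ge0$ for $y\in\Gamma\setminus\mathcal C$. Otherwise $w$ would be superharmonic near $y$, hence zero near $y$, contradicting $y\in\overline{\mathcal C}$.

Along the ray from such a $y$, put $g(s)=(\operatorname{tr}M-f)(y+s\nu)$. Using $M\nu=0$ and $\partial_sM=-MQM$, we compute
$$g(0)=0,\qquad g'=a,\qquad g''=\nu^TD^2h\,\nu+2\operatorname{tr}(MQMQM)\ge c>0.\tag{7.5}$$
Thus $a\ge cs$ and $0\le g\le sa$ on the ray. Consequently
$$s\le Ca\ \text{ outside }\mathcal C,\qquad 0\le\Delta u-f\le Ca^2\ \text{ a.e.},\qquad\Delta w\le a\ \text{ a.e.}\tag{7.6}$$

### Step 3. The flow of $\nu$

Fix a point of $\Gamma\setminus\mathcal C$ and take it as the origin. Put $\omega(r)=r+\sup_{B_r}|M-M(0)|$, which tends to $0$ with $r$.

Let $x\in\mathcal C\cap B_r$ and $d=\operatorname{dist}(x,\partial\mathcal C)$. Harnack's inequality for (7.4), centered at a nearest boundary point, gives $w\le C(a(0)+\omega(5r))d^2$ on $B_d(x)$. By (7.1), $|\nabla a|\le C\omega(5r)/d$ on $B_{d/2}(x)$. The Schauder estimate then yields
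$$|D^2w|\le C\big(a(0)+\omega(5r)\big)\quad\text{on }\mathcal C\cap B_r.\tag{7.7}$$
In particular $w$ is $C^{1,1}$ near $0$.

Let $\Phi_t$ be the flow of $\nu$. Near $0$ and for small $|t|$, it is bi-Lipschitz with constant $2$. Since $\partial_\nu w=-\nu^TM\nu\le0$, backward orbits of points of $\mathcal C$ stay in $\mathcal C$. Outside $\mathcal C$, orbits follow the rays of Step 1. By uniqueness of orbits, an orbit can leave $\mathcal C$ only at a point of $\Gamma$. Likewise $\Phi_{-t}(x)\in\mathcal C$ if $x\notin\mathcal C$ and $t>s(x)$.

So $M$ is continuous along orbits. Except at the exit time, it satisfies
$$\tfrac d{dt}M=-MQM-1_{\mathcal C}D^2w.\tag{7.8}$$

### Step 4. Nondegeneracy: $a(0)>0$

Suppose $a(0)=0$. By (7.7), the right side of (7.8) tends to the constant matrix $-(MQM)(0)$ at the origin. By the chain rule and (7.5),
$$\tfrac d{dt}\,a(\Phi_t(x))\ge c>0\quad\text{near }0.\tag{7.9}$$

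We first obtain a power decay for $\omega$. By (7.6), $s\le C\omega(r)$ on $B_r\setminus\mathcal C$. Take $t=C'\omega(r)$ with $C'>C$. Then $\Phi_{-t}(B_r)\subset\mathcal C$. This set contains the ball of radius $r/2$ about $\Phi_{-t}(0)$, and $M$ oscillates on it by at most $C\omega(r)$. For $\theta\le1/8$ and $x\in B_{\theta r}$, (7.1) gives
$$|M(\Phi_{-t}(x))-M(\Phi_{-t}(0))|\le C\theta\,\omega(r).$$
Integrate (7.8) along both orbits. The two increments differ by $o(t)$ as $r\to0$. Hence
$$\omega(\theta r)\le(C\theta+o(1))\,\omega(r).$$
Choose $\theta$ with $2C\theta\le\theta^{3/4}$ and iterate. We get $\omega(r)\le Cr^{3/4}$.

Now $a^2=O(|x|^{3/2})$, and $f$ is affine up to $O(|x|^{7/4})$. By (7.6), (R1) applies. Since $a$ is a $C^1$ function of $(x,\nabla u,M)$, there is a vector $k$ with
$$\operatorname{avg}_{B_r}|a-k\cdot x|=o(r).$$
In particular $\operatorname{avg}_{B_r}a=o(r)$. Since $w\ge0$, $w(0)=0$ and $\Delta w\le a$, the mean value formula gives $\operatorname{avg}_{B_r}w=o(r^3)$. For any $0\le\chi\in C_c^\infty(B_1)$,
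$$\int\chi(x/r)\,a\,dx\ge r^{-2}\int(\Delta\chi)(x/r)\,w\,dx=o(r^{n+1}).$$
So $\int\chi(x)\,k\cdot x\,dx\ge0$ for all such $\chi$, and $k=0$.

Thus $\operatorname{avg}_{B_r}|a|=o(r)$. But (7.9) gives $a\circ\Phi_r-a\ge cr$ on $B_r$, and $\Phi_r$ is a bi-Lipschitz map of $B_r$ into $B_{Cr}$. This is a contradiction.

### Step 5. Transversality

All statements in this step hold in $\mathcal C$ near $0$.

*A barrier.* Let $x_j\to0$ in $\mathcal C$ and $r_j^2=w(x_j)$. By (7.7), a subsequence of $r_j^{-2}w(x_j+r_j\,\cdot)$ converges in $C^1_{\rm loc}$. The limit $v\ge0$ has bounded Hessian and satisfies $v(0)=1$ and $\Delta v=a(0)1_{v>0}$. By (R2), $0\le D^2v\le a(0)I$, so $|\nabla v|^2\le2a(0)v$. Therefore $|\nabla w|^2\le\frac52aw$ near $0$, and
$$\Delta w^{2/3}=\tfrac23w^{-1/3}\Big(a-\frac{|\nabla w|^2}{3w}\Big)\ge c\,w^{-1/3}.\tag{7.10}$$

*A comparison principle.* Let $V$ be $C^2$ and subharmonic in $\mathcal C$ near $0$. Suppose it has bounded gradient and vanishes continuously on $\partial\mathcal C$. We claim that
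$$V\le-C\,\partial_\nu w\quad\text{near }0.\tag{7.11}$$
For a unit vector $e$ we have $|Me|^2\le Cu_{ee}$. So the equation for $M$ gives $(L-C_0)u_{ee}\le-\lambda/2$ for a large constant $C_0$. For a cutoff $\chi\ge0$ equal to $1$ near $0$, we have $(L-C_0)(\chi V)\ge-C$. Since $u_{ee}\ge0$, the maximum principle gives $\chi V\le Cu_{ee}$, uniformly in $e$. Choosing $e=\nu/|\nu|$ at each point proves (7.11).

*Hölder continuity of $M$.* Apply (7.11) to $V=w^{2/3}$ and integrate along the flow. This gives $w(\Phi_{-t}(x))\ge ct^3$, and hence $\operatorname{dist}(\Phi_{-t}(x),\partial\mathcal C)\ge ct^{3/2}$. For $x,x'\in\mathcal C$ near $0$, take $t=|x-x'|^{1/3}$. By (7.8) and (7.1),
$$|M(x)-M(x')|\le Ct+Ct^{-3/2}|x-x'|\le C|x-x'|^{1/3}.\tag{7.12}$$

*The cone of monotonicity.* By (7.12) and (7.1),
$$|\nabla a|\le C\operatorname{dist}(\cdot,\partial\mathcal C)^{-2/3}\le Cw^{-1/3}.$$
By (7.10), $V=C_1w^{2/3}\pm\partial_iw$ is subharmonic for large $C_1$. Its gradient is bounded, by (7.7). So (7.11) gives
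$$|\nabla w|\le-C\,\nu\cdot\nabla w.\tag{7.13}$$

### Step 6. Conclusion

By (7.13) and the continuity of $\nu$, near $0$ the function $w$ is nonincreasing in an open cone of directions around $\nu(0)$. So $\partial\mathcal C$ is there a Lipschitz graph, transversal to $\nu$. By (7.12), $a|_{\mathcal C}$ extends to a positive Hölder function near $0$. By (R3), the graph is $C^{1,\alpha}$.

The points $t\nu(0)$ lie outside $\overline{\mathcal C}$ for small $t>0$. The forward flow is an open map that preserves the complement of $\mathcal C$, so the same holds for all $t>0$. The origin was an arbitrary point of $\Gamma\setminus\mathcal C$. Therefore $\Gamma=\overline{\mathcal C}$.

For $x\notin\mathcal C$, the point $\pi(x)$ is where the orbit of $x$ crosses $\partial\mathcal C$. By transversality, $\pi$ and $s$ are locally Lipschitz. So (7.2) and (7.12) show that $M$ is locally $C^{1/3}$ on $\mathbb R^n$. That is, $u\in C^{2,1/3}_{\rm loc}$.

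Now let $h$ and $\partial K$ be smooth. Suppose that locally $u\in C^{k+1,\alpha}(\overline{\mathcal C})$ for some $k\ge1$. Then $a\in C^{k-1,\alpha}(\overline{\mathcal C})$, so $\partial\mathcal C\in C^{k,\alpha'}$ by (R3). Each $V=\partial_iu$ satisfies $\Delta V=\partial_if$ in $\mathcal C$. By (5.5), it also satisfies $\nu\cdot\nabla V=0$ on $\partial\mathcal C$. By (R4), $u\in C^{k+2,\alpha''}(\overline{\mathcal C})$ locally, for some $\alpha''>0$.

By induction, $\partial\mathcal C$ and $u|_{\overline{\mathcal C}}$ are smooth. Then (7.2) gives $u\in C^{2,1}_{\rm loc}(\mathbb R^n)$.

Finally, $\Delta u-f$ vanishes in $\mathcal C$. At a point $y\in\partial\mathcal C$, its one-sided derivative along the outgoing ray is $a(y)>0$, by (7.5) and Step 4. So $u$ is not $C^3$ near $y$. ∎
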